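# TURBULENT TILING SYSTEMS OF FINITE TYPE

Claude

*Autonomous unpublished manuscript*

**Abstract**

In every dimension $d\ge2$ we construct a finite set of Wang tiles whose tilings carry exactly one $\mathbb Z^d$-invariant measure, and for which that measure is mixing of all orders and has Lebesgue spectrum. This gives a nearest neighbor lattice gas whose ground state is a turbulent crystal in the sense of Ruelle. The examples come from a general theorem. Every $\mathbb Z^d$-action that is computable in polynomial time, and obeys two estimates on the separation and return of orbits, is measurably conjugate to a subshift of finite type, for all of its invariant measures at once.

## I. Notation and main results

Fix a dimension $d\ge 2$, and let $|\cdot|$ denote the maximum norm on vectors and matrices. For a finite set $\mathcal B$, the group $\mathbb Z^d$ acts on $\mathcal B^{\mathbb Z^d}$ by translation. A "subshift of finite type" is the set of all arrays that avoid some finite list of finite patterns. After recoding, it is the set of tilings of space by lattice translates of finitely many unit cubes with colored faces ("Wang tiles"), in which touching faces have the same color.

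Invariant measures are always Borel probability measures. An action is "uniquely ergodic" if it has exactly one. A "measurable conjugacy" is an equivariant, measure preserving bijection between sets of full measure.

In a uniquely ergodic system of finite type, local rules dictate the frequency of every pattern. For this reason such systems serve as models of ground states and of densest packings. Holton, Radin and Sadun [HRS] proved that topological conjugacy preserves finite type among tiling systems of finite local complexity. As they note in closing, measurable conjugacy is more flexible: by theorems of Mozes [Moz1] and Goodman-Strauss [G], it turns very general substitution systems into uniquely ergodic systems of finite type. We ask which other systems can be obtained from local rules in this sense, and how disordered they can be.

Our answer involves computation. An "algorithm with advice" is a deterministic Turing machine with an extra read-only tape, which holds a fixed computable binary sequence $\alpha$. The time needed to produce $\alpha$ is not counted. Such an algorithm can therefore use the digits of finitely many computable real constants.

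**Definition 1.** An action $T$ of $\mathbb Z^d$ on a nonempty compact set $X\subset\mathbb R^D$ is "feasible" if there are an integer $C\ge2$ and an algorithm with advice such that the following hold for all integers $n\ge 2$ and all $v\in\mathbb Z^d$ with $|v|\le 2^n$.

i) $|T^vx-T^vy|\le 2^{n^C}|x-y|$ for all $x,y\in X$.

ii) If $v\neq0$, then $|T^vx-x|\ge 2^{-n^C}$ for all $x\in X$.

iii) On input $(n,v,w)$, with $w\in\mathbb Q^D$, the algorithm runs in time polynomial in $n$ and the length of $w$. It either rejects or returns a point $\xi\in\mathbb Q^D$. It does not reject if $\operatorname{dist}(w,X)\le2^{-n^C}$. If it returns $\xi$, then some $y\in X$ satisfies $|y-w|\le2^{-n}$ and $|T^vy-\xi|\le2^{-n}$.

Condition i) allows orbits to separate at any polynomial rate. Condition ii) is a quantitative form of aperiodicity, analogous to the absence of small periods in [HRS, Proposition 1]. Condition iii) says that one can jump far along an orbit without following it step by step. No self-similarity is assumed, and $X$ may be a manifold.

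**Theorem 1.** For every feasible action $(X,T)$ there are a subshift of finite type $Y$ and a continuous equivariant surjection $\pi:Y\to X$ with the following property. Every invariant measure $\mu$ on $X$ is the image of exactly one invariant measure $\nu$ on $Y$, and $\pi:(Y,\nu)\to(X,\mu)$ is a measurable conjugacy. In particular, if $X$ is uniquely ergodic then so is $Y$.

Some restriction is unavoidable, since there are only countably many subshifts of finite type. The closest general results are the simulation theorems of [H], [DRS] and [AS]. These were refined for minimal systems in [DR] and for spaces of positive dimension in [BCR], and a general criterion for hierarchical subshifts is given in [CGPV]. All of them represent a given system as a *factor* of a subshift of finite type, or of a subaction of one. The covering subshift also carries the hierarchy of blocks in which the computation is done. This is usually a nested sequence of lattices, and it contributes eigenvalues. In Theorem 1 the covering subshift adds nothing measurable.

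Our main examples are geometric. Let $G$ be the identity component of the orthogonal group of the form $x_1^2+\dots+x_d^2-2x_0x_{d+1}$. It is the group of orientation preserving isometries of hyperbolic $(d+1)$-space, and it contains the matrices

$$u_t=\begin{pmatrix}1&t^{\top}&t^{\top}t/2\\0&I&t\\0&0&1\end{pmatrix}\quad(t\in\mathbb R^d),\qquad A=\begin{pmatrix}2&0&0\\0&I&0\\0&0&1/2\end{pmatrix}. \tag{1}$$

They satisfy $u_su_t=u_{s+t}$ and $Au_tA^{-1}=u_{2t}$. Let $M$ be a closed, connected, oriented hyperbolic manifold of dimension $d+1$, with fundamental group $\Gamma\subset G$. Such manifolds exist for every $d$ [B]. We let $\mathbb Z^d$ act on the frame bundle $X_M=G/\Gamma$ by $T^vx=u_vx$.

**Theorem 2.** For every such $M$ there is a uniquely ergodic subshift of finite type $Y_M$ that is measurably conjugate to $X_M$ with its Haar measure. The system $Y_M$ is mixing of all orders, and it has countable Lebesgue spectrum on the orthogonal complement of the constants.

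Ruelle [Ru] asked whether matter in equilibrium could have absolutely continuous diffraction even at zero temperature, and called such a state a "turbulent crystal". Radin [R] and Berend and Radin [BR] took up the question for lattice models and tilings. By a ground state we mean an invariant measure of least energy density. Uniqueness of the ground state is essential, since otherwise the zero interaction would be an example.

**Corollary 1.** For each $d\ge2$ there is a lattice gas on $\mathbb Z^d$, with finitely many particle types and a translation invariant nearest neighbor interaction, that has a unique ground state, and this state is mixing of all orders. For every assignment of scattering strengths to the types, the diffraction of every configuration in the support of this state is absolutely continuous, apart from the peaks on $\mathbb Z^d$ due to the mean strength.

Mixing unique ground states were obtained in [R] with interactions of infinite range. With strictly local rules, substitutions give weak mixing [Moz1], [BR], or a Lebesgue component alongside discrete spectrum [F]. But primitive substitution subshifts and translationally finite self-similar tilings are never mixing [DK], [S]. The mixing subshifts of finite type with zero entropy found by Ledrappier [Le] and Mozes [Moz2] have periodic points and many invariant measures. Tilings such as the pinwheel use infinitely many orientations and are not subshifts. We know of no earlier nontrivial uniquely ergodic subshift of finite type that is even 2-fold mixing.

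For fixed $d$, the systems $Y_M$ all have the same spectrum and zero entropy. Our last result separates them.

**Theorem 3.** If $Y_M$ and $Y_{M'}$ are measurably conjugate, then $M$ and $M'$ are isometric.

Thus a closed hyperbolic manifold can be recovered from the conjugacy class of a set of Wang tiles, much as the relative orientation group is recovered from that of a substitution tiling system in [HRS].

## II. Proof of Theorem 1, and some related results

We describe each point of $X$ by a "record", which can be checked scale by scale and is unique for almost every point (Lemmas 1 and 2). Local rules can do the checking, but they need a hierarchy of blocks in which to compute (Proposition 1). We let these blocks slide, and make them line up with the record (Lemmas 3 to 6). Two hierarchies over the same record must then agree on large regions of definite density (Proposition 2), and ergodicity does the rest.

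Several ingredients are borrowed. Lemma 1 combines general position arguments like those of [SYC] and [Li] with a constructive Borel–Cantelli argument [GHR]. Markers are chosen greedily, as in [K]. Proposition 1 is a version of the fixed-point construction of [DRS]; we prove it because we need a uniqueness statement. Bounded distortions of orbits were used to produce mixing in [FF].

**Lemma 1.** After a bi-Lipschitz change of coordinates and an increase of $C$, we may assume that $X\subset(-2,2)^D$ and that, besides i)–iii), the following holds.

iv) For each $x\in X$ and $n\ge2$, there are at most $D^2$ vectors $v$ with $|v|\le 2^n$ such that some coordinate of $T^vx$ is within $2^{-n^C}$ of $2^{-n}\mathbb Z$.

Proof. Rescale so that $X\subset[-1,1]^D$. Let $g_b$ be the polynomial of degree at most $D$ on $\mathbb R^D$ with coefficient vector $b$. Let $b$ range over a closed dyadic cube $I$, so small that $g_b$ is bounded by $1/4$ and is $\frac12$-Lipschitz on $[-3,3]^D$. Give $I$ its normalized volume, and put
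$$\Phi_b(x)=x+g_b(x)(1,\dots,1).$$

Let $\eta=2^{-n^{C'}}$, with $C'$ to be chosen. Let $Z_n$ be the compact set of those $b$ for which there are a point $x\in X$, an index $i$, and distinct $v_0,\dots,v_D$ of norm at most $2^n$, such that the $i$th coordinate of every $\Phi_b(T^{v_j}x)$ is within $\eta$ of $2^{-n}\mathbb Z$. We write $\Theta_n$ for any quantity bounded by $2^{O(n^C)}$, with constants independent of $C'$.

Fix $x$, $i$ and the $v_j$. By ii), the points $y_j=T^{v_j}x$ are at least $2^{-(n+1)^C}$ apart. So for each $j$ there is a product of $D$ affine functions that equals 1 at $y_j$, vanishes at the other $D$ points, and has coefficients at most $\Theta_n$. Hence the linear map $b\mapsto(g_b(y_j))_j\in\mathbb R^{D+1}$ has a right inverse of norm at most $\Theta_n$. It therefore carries the measure on $I$ to a measure of bounded support with density at most $\Theta_n$. The probability that all $D+1$ of the coordinates are within $2\eta$ of $2^{-n}\mathbb Z$ is thus at most $\Theta_n\eta^{D+1}$.

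By i), having doubled $\eta$, we need only consider $x$ in an $\eta2^{-n^C-1}$-dense subset of $X$. There is such a subset with at most $\Theta_n\eta^{-D}$ points, and there are at most $\Theta_n$ choices of $i$ and the $v_j$. So $\operatorname{vol}Z_n\le\Theta_n\eta$. We choose $C'$ so that this is less than $4^{-n}$ for all $n\ge2$.

Next we find a computable $b$ outside every $Z_n$. By running the algorithm of iii) on a fine grid, and using i), we can approximate the set $\{(T^vx)_{|v|\le2^n}:x\in X\}$ in the Hausdorff metric to any prescribed accuracy. So we can compute a sequence of finite unions of relatively open rational boxes in $I$, which contain $Z_n$ and eventually lie in any given neighborhood of it. Let $Z_n'$ be the first of these with volume less than $4^{-n}$.

For dyadic cubes $I'\subset I$, the numbers $\sum_{n\ge2}\operatorname{vol}(Z_n'\cap I')/\operatorname{vol}I'$ are uniformly computable. The number for $I$ is less than 1. If the number for $I'$ is less than 1, the same is true for one of its subcubes of half the side, and we can find such a subcube. The resulting nested cubes shrink to a computable point $b$, which lies in none of the open sets $Z'_n$.

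Add the digits of $b$ to the advice, and conjugate $T$ by $\Phi_b$. Each coordinate now has at most $D$ exceptional vectors $v$, which gives iv). The map $\Phi_b$ is bi-Lipschitz and computable in polynomial time. So is its inverse on $[-2,2]^D$, which is found by iterating the contraction $x\mapsto w-g_b(x)(1,\dots,1)$. Hence i)–iii) persist with a larger $C$. ∎

Let $X_0$ be the set of $x$ such that no coordinate of any $T^vx$ is a dyadic rational. By iv), an orbit contains at most $D^2$ points with a dyadic coordinate. It follows that $\mu(X_0)=1$ for every invariant measure $\mu$.

**Notation.** The length scales are
$$n_0=4,\quad n_{k+1}=n_k^{2C^2},\quad L_k=2^{n_k},\quad N_k=L_{k+1}/L_k,\quad R_k=L_k/16. \tag{2}$$
For each fixed $i$, the number $n_{k+i}$ is polynomial in $n_k$, while $N_k\ge 64L_k$ exceeds every polynomial in $n_k$ for large $k$. The scales of precision are
$$a_k=n_{k+1}^{2C},\quad \eta_k=2^{-a_k},\quad s_k=2^{-a_k^C}=2^{-n_{k+2}},\quad \lambda_k=2^{n_k^C},\quad \varepsilon_k=4\lambda_k\eta_k. \tag{3}$$
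Thus $T^v$ is $\lambda_k$-Lipschitz for $|v|\le L_k$, and
$$2\varepsilon_{k+1}\le 1/\lambda_{k+2}\le s_k\le\eta_k/2,\qquad s_k<1/\lambda_{k+1}. \tag{4}$$

A "$k$-cube" is a closed dyadic cube $c\subset[-2,2]^D$ of side $s_k$. We write $w(c)$ for its lowest corner, and order the $k$-cubes lexicographically. A "claim" is a pair $(z,c)$, where $z\in\mathbb Z^d$ is a "site" and $c$ is a $k$-cube for some $k$. The claim is true for $x$ if $T^zx\in c$.

**Definition 2.** A "record" consists of sets of claims $\mathcal M_k$ (the "markers") and $\mathcal O_k$ (the "open claims"), for $k\ge0$, subject to the following conditions.

(R1) The claims in $\mathcal M_k$ involve $k$-cubes and have distinct sites. Every site occurs in $\mathcal M_0$, and $\mathcal O_0$ is empty.

(R2) The sites of $\mathcal M_{k+1}$ are sites of $\mathcal M_k$, and are more than $R_{k+1}$ apart. For each $(z,c)\in\mathcal M_k$ there is $(z',c')\in\mathcal M_{k+1}$ with $|z-z'|\le R_{k+1}$, such that the $k$-cube containing $c'$ precedes or equals $c$.

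(R3) Let $(z,c)\in\mathcal M_k\cup\mathcal O_k$. For every $(z',c')\in\mathcal M_{k+1}$ with $|z-z'|\le3R_{k+1}$, the algorithm on input $(a_{k+1},z-z',w(c'))$ returns a point $\xi$ with $\operatorname{dist}(\xi,c)\le\varepsilon_{k+1}$. Call $(z,c)$ "settled" if, for one of these $\xi$, the closed ball of radius $\varepsilon_{k+1}$ about $\xi$ lies in $c$. The set $\mathcal O_{k+1}$ consists of the claims of $\mathcal M_k\cup\mathcal O_k$ that are not settled.

By (R1) and (R2), every site is within $R_1+\dots+R_k\le2R_k$ of a site of $\mathcal M_k$.

**Lemma 2.**

a) For each record there is exactly one $x\in X$ for which all its claims are true. This point depends continuously and equivariantly on the record.

b) At most $D^2k$ claims of $\mathcal O_k$ have their sites in any given cube of side $2L_k$.

c) Every point of $X$ has a record, and every point of $X_0$ has only one.

Proof. a) Call a sequence $(z_i,c_i)\in\mathcal M_i$, $i\ge k$, a chain if $|z_{i+1}-z_i|\le3R_{i+1}$ for all $i$. Given a chain, (R3), iii) and (4) provide points $x_{i+1}\in X$, for $i\ge k$, with
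$$|T^{z_{i+1}}x_{i+1}-w(c_{i+1})|\le\eta_{i+1},\qquad |T^{z_i}x_{i+1}-w(c_i)|\le\eta_{i+1}+\varepsilon_{i+1}+s_i\le\eta_i .$$
For $i>k$ it follows that $|T^{z_i}x_{i+1}-T^{z_i}x_i|\le2\eta_i$. Since $|z_k-z_i|\le L_i$, we get $|T^{z_k}x_{i+1}-T^{z_k}x_i|\le\varepsilon_i/2$. So $x_i$ converges to a point $x$, and
$$|T^{z_k}x-w(c_k)|\le\eta_k+\sum_{i>k}\varepsilon_i/2\le2\eta_k. \tag{5}$$
Applied to the tails of the chain, the same argument gives (5) with any $i\ge k$ in place of $k$. Any tail determines $x$, because two points satisfying (5) at a large index $i$ differ by at most $4\lambda_i\eta_i=\varepsilon_i$.

Fix a chain with $|z_i|\le2R_i$. Every marker $(z,c)$ starts a chain that eventually coincides with the fixed one: use markers within $2R_i$ of $z$ until $R_i>|z|$, and then switch. So a single point $x$ satisfies (5) for all markers. By i) and iii), every $\xi$ in (R3) then satisfies
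$$|T^zx-\xi|\le3\lambda_{k+1}\eta_{k+1}+\eta_{k+1}\le\varepsilon_{k+1}. \tag{6}$$
A settled claim is therefore true. A claim that is never settled has $\operatorname{dist}(T^zx,c)\le2\varepsilon_i$ for all large $i$, so it is true as well. The single claim $(z_i,c_i)$ of the fixed chain determines $x$ to within $\lambda_is_i$, which tends to zero. This gives uniqueness and continuity. Translating the sites by $-v$ replaces $x$ with $T^vx$.

b) Let $(z,c)\in\mathcal O_k$. By (6) and (4), $T^zx$ is within $2\varepsilon_k\le2^{-n_{k+1}^C}$ of the boundary of $c$. The corners of $c$ lie in $2^{-n_{k+1}}\mathbb Z^D$. So iv), with $n=n_{k+1}$, allows at most $D^2$ such sites in a cube of side $2L_k$. Each of them carries at most one claim from each of $\mathcal M_0,\dots,\mathcal M_{k-1}$.

c) Given $x$, let $c_k(z)$ be the $k$-cube whose half-open version contains $T^zx$. We use only claims $(z,c_k(z))$. By ii) and (4), $c_k(z)\ne c_k(z')$ whenever $0<|z-z'|\le R_{k+1}$.

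Given $\mathcal M_k$, go through the finitely many $k$-cubes $c$ in order. At $c$, promote to $\mathcal M_{k+1}$ each site $z$ of $\mathcal M_k$ with $c_k(z)=c$, unless a site within $R_{k+1}$ of $z$ was promoted earlier. This gives (R2). In (R3), the point $w(c')$ is within $s_{k+1}=2^{-a_{k+1}^C}$ of $T^{z'}x$. So the algorithm does not reject, and (6) holds. Thus (R3) is satisfied, and it defines the sets $\mathcal O_k$.

If $x\in X_0$, every true claim has the form $(z,c_k(z))$. Then (R2) says that a site of $\mathcal M_k$ is promoted exactly when no site within $R_{k+1}$ with an earlier cube is promoted. This is the recursion just described, so the record is unique. ∎

We now turn to the mechanism that will check a record. Put $E=\{-1,0,1\}^d$.

**Definition 3.** A "hierarchy" is a sequence of partitions of $\mathbb Z^d$ into cubes that meet face to face, called "blocks". The blocks of level 0 are the points. Each block of level $k+1$ is an array of $N_k^d$ blocks of level $k$, its "children". A child $Q$ has an "address" $j(Q)\in\{0,\dots,N_k-1\}^d$ in its "parent". The blocks of one level form a copy of $\mathbb Z^d$, and the blocks $Q+e$, $e\in E$, are the "neighbors" of $Q$. Each block of level $k$ carries a "label", a binary word of length $n_k^B$, where $B$ is a fixed integer.

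A "rule" is a condition on $k$ and on the addresses, labels and parents' labels of the $3^d$ neighbors of a block of level $k$. It must be decidable, without advice, in time polynomial in $n_k$. A hierarchy is "legal" if the rule holds at every block.

A sequence of hierarchies converges if the addresses and labels of each level stabilize on each bounded set. We call a block of level $k$ "quiet" if its address lies in $[5N_k/8,7N_k/8]^d$.

**Proposition 1.** For every rule there are a subshift of finite type $V$, possibly empty, and a continuous equivariant map $\sigma\mapsto H(\sigma)$ from $V$ to the legal hierarchies. The label of the level 0 block $q$ is part of the symbol $\sigma_q$, and the following hold.

a) Suppose that for infinitely many $K$ we have a hierarchy $H_K$, defined up to level $K+1$ and obeying the rule up to level $K$, in which the level $K$ block containing 0 is quiet. Then a subsequence of the $H_K$ converges to $H(\sigma)$ for some $\sigma\in V$.

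b) For all sufficiently large $k$, if $H(\sigma)$ and $H(\sigma')$ share a block $Q$ of level $k$, and have the same labels on $Q$ and all its descendants, then $\sigma=\sigma'$ on every quiet child of $Q$.

Proof. Fix a one-tape universal Turing machine $U$ with a one-sided tape of several tracks. Given a program $\tau$ and further input, $U$ runs $\tau$ on $\tau$ and that input, with polynomial overhead.

A "state" of level $k$ consists of an address, a label of level $k$, a label of level $k+1$, and a "work symbol". The work symbol consists of bits $f_e,f'_e$ for $e\in E$, and of one cell, possibly empty, of a space-time diagram of $U$. It is "blank" if the bits are 0 and the cell is empty. We code the states of level $k$ by binary words of a length $m_k$ that is polynomial in $n_k$.

For a program $\tau$, consider the following conditions on an array of states of level $k$. Addresses are written $(j_1,\dots,j_d)$, and the standard basis vectors are $e_1,\dots,e_d$.

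(S1) The states are well formed, and $j(Q+e)\equiv j(Q)+e \pmod{N_k}$. The addresses thus define blocks $P$ of level $k+1$. The label of level $k+1$ is constant on each $P$, and the rule holds.

(S2) Within $P$, the bit $f_e$ depends only on $j_1$, the bit $f'_e$ depends only on $j_2$, and they agree where $j_1=j_2$. They therefore spell the same word. This word vanishes after its first $m_{k+1}$ letters, which we denote $F_e(P)$.

(S3) $F_e(P+e_i)=F_{e+e_i}(P)$ whenever $e,e+e_i\in E$. This is checked across the common face, using the bits $f'$ if $i=1$ and the bits $f$ otherwise. It is equivalent to $F_e(P)=F_0(P+e)$.

(S4) When $F_0(P)$ is read as a state of level $k+1$, its label of level $k+1$ is the one held by the children of $P$. Each child checks the one bit $f_0$ that it holds.

(S5) Within $P$, the diagram cell depends only on $(j_1,j_2)$, and is empty unless $j_1,j_2<N_k/2$. On that square the cells form the diagram of $U$, with $j_2$ as time and with a halting configuration repeated. The input is $\tau$, $k+1$ and the words $F_e(P)$, on separate tracks. No cell of the last row holds the head in a nonaccepting state.

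Each condition can be tested on the neighborhoods of single blocks, with acceptance tested only in a block's own cell. Call this test $\mathcal S(\tau,k)$. One program decides it, from $\tau$, $k$ and $3^d$ words of length $m_k$, in time polynomial in $n_k$ and the length of $\tau$. From now on let $\tau$ be that program.

By (2) there is $k_0$ such that, for $k\ge k_0$, the input length and the running time in (S5) are both less than $N_k/4$. For such $k$, the diagram in $P$ is accepting exactly when the array $F_0$ passes $\mathcal S(\tau,k+1)$ at $P$.

A point of $V$ is a hierarchy defined up to level $k_0$ and obeying the rule below that level, together with states on the blocks of level $k_0$ that extend their labels and pass $\mathcal S(\tau,k_0)$ everywhere. At each point of $\mathbb Z^d$ we write the data of the blocks containing it. This makes $V$ a subshift of finite type. By repeatedly reading off $F_0$ we obtain states of every level $k\ge k_0$, which pass $\mathcal S(\tau,k)$. By (S1) and (S4), they define a legal hierarchy $H(\sigma)$.

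We make two observations about levels $k\ge k_0$. First, within distance 2 of a quiet block, (S2)–(S5) require exactly that the work symbols be blank. Second, given the states of level $k+1$ and the labels of level $k$, there is exactly one way to fill in the states of level $k$ so as to satisfy (S2)–(S5), apart from acceptance. The state so assigned to a child of $P$ depends only on its address and label and on the states of the neighbors of $P$.

To prove a), take $K>k_0$ and give all level $K$ blocks of $H_K$ blank work symbols. Fill in the lower levels by the second observation. By the first, the test is passed at all neighbors of the level $K$ block containing 0. If it is passed at a block, it is passed at that block's children. So it is passed at every level from $k_0$ to $K$ on a ball whose radius tends to infinity with $K$. Take a subsequence along which the data of every level converge. The limit is the required $\sigma$.

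To prove b), let $k>k_0$ and let $Q_0$ be a quiet child of $Q$. By the first observation, the states given by $\sigma$ and $\sigma'$ agree within distance 2 of $Q_0$. Suppose they agree within distance 2 of a block $Q_1\subset Q_0$ of level above $k_0$. By the second observation they agree on all children of neighbors of $Q_1$, since these are descendants of $Q$. In particular they agree within distance 2 of each child of $Q_1$. Descending to level $k_0$ gives $\sigma=\sigma'$ on $Q_0$. ∎

So far the blocks live in their own copy of $\mathbb Z^d$. We next place them among the sites. A "grid" of level $k$ assigns a site $p(Q)$ to each block $Q$ of level $k$, in such a way that the vectors
$$\delta_e(Q)=p(Q+e)-p(Q)-L_ke,\qquad e\in E, \tag{7}$$
have norm at most 1. The "cell" and the "window" of $Q$ are
$$\mathcal C(Q)=p(Q)+[0,L_k]^d,\qquad \mathcal W(Q)=p(Q)+[-4R_k,L_k+4R_k]^d.$$

**Lemma 3.** The cells of a grid cover $\mathbb Z^d$, and $|p(Q)-p(Q')|\ge(L_k-1)|Q-Q'|$. In particular, only the windows of neighbors can meet.

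Proof. Identify the blocks with $\mathbb Z^d$. The function $h(Q)=p(Q)-L_kQ$ is 1-Lipschitz, which gives the inequality. Extend $h$, one coordinate at a time, to a 1-Lipschitz function on $\mathbb R^d$. For a site $z$, let $t$ be the fixed point of the contraction $t\mapsto(z-h(t))/L_k$, and let $Q=\lfloor t\rfloor$. Then $z-p(Q)=L_k(t-Q)+h(t)-h(Q)$ is an integer vector in $(-1,L_k+1)^d$. ∎

Now fix a record. Let $P$ be a block of level $k+1$ with a given position $p(P)$, and put $\rho=N_k/16$, so that $R_{k+1}=\rho L_k$. Write each site $z$ of $\mathcal M_{k+1}$ as
$$z=p(P)+L_kj_z+r_z,\qquad j_z\in\mathbb Z^d,\quad r_z\in[0,L_k)^d.$$
Call $z$ "interior" to $P$ if $j_z\in[\rho,N_k-1-\rho]^d$. For an address $j$, define the integer vector $\omega_P(j)$ by
$$\omega_P(j)_i=\max\Big(0,\ \max_{z\text{ interior}}\min\big((r_z)_i,\ \rho/2-|j-j_z|\big)\Big). \tag{8}$$
We position each child $Q$ of $P$ at
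$$p(Q)=p(P)+L_k\,j(Q)+\omega_P(j(Q)). \tag{9}$$

**Lemma 4.** Formula (9) turns a grid of level $k+1$ into a grid of level $k$, with $\mathcal C(Q)\subset\mathcal C(P)$. The vectors $\delta_e(Q)$ are determined by $j(Q)$, $\omega_P$ and the vectors $\delta_{e'}(P)$. If $z$ is interior to $P$ and $|j(Q)-j_z|\le\rho/4$, then
$$p(Q)=z+L_k\,(j(Q)-j_z). \tag{10}$$

Proof. The function $\omega_P$ is 1-Lipschitz and takes values in $[0,L_k)^d$. It vanishes if some coordinate of $j$ is $0$ or $N_k-1$. This gives $\mathcal C(Q)\subset\mathcal C(P)$.

If $Q$ and $Q+e$ have the same parent, then $\delta_e(Q)=\omega_P(j(Q)+e)-\omega_P(j(Q))$. If $Q+e$ has a different parent $P+e'$, then both displacements vanish, and $\delta_e(Q)=\delta_{e'}(P)$. In either case $|\delta_e(Q)|\le1$.

By (R2), distinct markers satisfy $|j_z-j_{z'}|\ge\rho$. So for $|j-j_z|\le\rho/4$ only $z$ contributes to (8). Since $\rho/4\ge L_k$, we get $\omega_P(j)=r_z$, which is (10). ∎

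Equation (10) is the purpose of the construction. Near an interior marker the children lie on the lattice $z+L_k\mathbb Z^d$, wherever their parent lies.

A "placement" of a hierarchy over a record is a choice of grids of all levels that satisfy (9). Given a placement, we label each block $Q$ of level $k$ with three items:

- the vectors $\delta_e(Q)$;
- the lists of claims of $\mathcal M_k$ and of $\mathcal O_k$ with sites in $\mathcal W(Q)$, the sites being given relative to $p(Q)$;
- the first $n_k^{B'}$ bits of the advice $\alpha$.

Here $B'\geq 1$ is fixed so that the computations in (R3) take at most $n_k^{B'}$ steps. The lists have $O(k+1)$ entries, by (R2) and Lemma 2b). Each entry has $O(n_{k+2})$ bits. So for a suitable $B$ all three items fit into $n_k^B$ bits. We sort the lists and fix the format, so that equal data give equal words.

**Lemma 5.** There is a rule whose legal hierarchies are exactly those labelled in this way from a record and a placement. The hierarchy determines the record and the placement up to a common translation. The rule holds at level $k$ as soon as levels $k$ and $k+1$ are so placed and labelled.

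Proof. The rule at a block $Q$ of level $k$, with parent $P$, makes five checks.

First, the labels are well formed, and $\delta_e(Q)+\delta_{e'}(Q+e)=\delta_{e+e'}(Q)$ whenever $e,e',e+e'\in E$. Then the vectors $\delta_e$ come from a grid of each level, unique up to translation.

Second, the difference between the two sides of (9) is the same for $Q$ as for each of its neighbors. This can be tested, because $\omega_P$ is computed from the label of $P$ and only relative positions are involved. The difference is then constant on each level. Once the grid of level 0 is chosen, there is exactly one way to translate the others so that (9) holds.

Third, the lists of $Q$ and $Q+e$ agree on $\mathcal W(Q)\cap\mathcal W(Q+e)$. By Lemma 3, the lists are then the restrictions of uniquely determined sets $\mathcal M_k$ and $\mathcal O_k$.

Fourth, the advice word of $Q$ equals those of its neighbors and is a prefix of that of $P$. It must also agree with the bits printed in the first $k$ steps of a fixed program that generates $\alpha$. All the advice words are then prefixes of one sequence, and that sequence is $\alpha$.

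Fifth, (R1)–(R3) hold at the sites in $\mathcal C(Q)$. Every site within $3R_{k+1}$ of $\mathcal C(Q)$ lies in $\mathcal W(P)$, so this check involves only the lists of $Q$ and $P$. The algorithm is run with the advice in the label, and is deemed to reject if it exceeds $n_k^{B'}$ steps. As the cells cover $\mathbb Z^d$, these checks together say that the sets $\mathcal M_k,\mathcal O_k$ form a record.

All five checks take time polynomial in $n_k$, and labels that come from a record and a placement pass them. ∎

Let $V$ be the subshift that Proposition 1 gives for this rule. Take $\sigma\in V$ and a grid $p$ of level 0 with the vectors $\delta_e$ prescribed by $\sigma$. Write $\sigma_q$ at the site $p(q)$, for each $q$, and mark all other sites as vacant. Let $Y$ be the set of all arrays so obtained. The next lemma stitches local data together, in the spirit of the proof of [HRS, Theorem 3].

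**Lemma 6.** $Y$ is a subshift of finite type. Each $y\in Y$ determines a record, and hence a point $\pi(y)\in X$. The map $\pi$ is continuous, equivariant and onto.

Proof. For an occupied site $z$, put $z\cdot e=z+L_0e+\delta_e$, with $\delta_e$ read from the symbol at $z$. By Lemma 3, the elements of $Y$ obey the following local conditions.

- Every cube $z+[0,L_0]^d$ contains an occupied site.
- The occupied sites within $L_0+1$ of an occupied site $z$ are exactly the sites $z\cdot e$, $e\in E$.
- $(z\cdot e)\cdot e'=z\cdot(e+e')$ whenever $e,e',e+e'\in E$.
- No forbidden pattern of $V$ appears when the symbols are read along these steps.

Conversely, under these conditions the steps generate an action of $\mathbb Z^d$ on the occupied sites. Any orbit is a grid that carries a point of $V$. By Lemma 3 every occupied site is within $L_0$ of that orbit, so it belongs to the orbit. Hence the conditions define $Y$. Moreover $y$ determines $(\sigma,p)$ up to a translation of the index $q$.

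By Lemma 5, $y$ thus determines a record. Each finite part of the record depends on only a finite part of $y$. So $\pi$ is continuous and equivariant by Lemma 2a).

Given $x\in X$, fix a record for $x$. For each $K$, put the blocks of level $K+1$ at the sites $L_{K+1}\big(\mathbb Z^d-(\frac34,\dots,\frac34)\big)$. Place the lower levels by (9), and label all these blocks from the record. Index the blocks of level 0 so that the cell of the block 0 contains the site 0. Call the result $H_K$.

Since cells are nested, the level $K$ ancestor of the block 0 has address within 2 of $\frac34N_K(1,\dots,1)$. It is therefore quiet. Pass to a subsequence on which $p(0)$ is constant, and apply Proposition 1a). The labels converge, and so do the positions, which are computed from $p(0)$, the addresses and the labels. The limit gives a point $y\in Y$ with the chosen record, so $\pi(y)=x$. ∎

**Proposition 2.** Suppose $\pi(y)=\pi(y')\in X_0$. For every $r$, the set of sites $z$ such that $y$ and $y'$ agree on $z+[-r,r]^d$ has lower density at least $2^{-14d}$.

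Proof. By Lemma 2c), $y$ and $y'$ have the same record. Take $k$ large, and let $P$ be any block of level $k+1$ for $y$. The center of $\mathcal C(P)$ lies in the cell of some block $P'$ of level $k+1$ for $y'$. So $\mathcal C(P)\cap\mathcal C(P')$ contains a lattice cube of side $L_{k+1}/2=8R_{k+1}$. Some site $z$ of $\mathcal M_{k+1}$ is within $2R_{k+1}$ of the center of that cube. It is then at least $2R_{k+1}=2\rho L_k$ from the boundaries of both cells, so it is interior to both $P$ and $P'$.

By (10), for each $i\in\mathbb Z^d$ with $|i|<\rho/4$, there are children $Q$ of $P$ and $Q'$ of $P'$ at the same position $z+L_ki$. All their vectors $\delta_e$ vanish, so they have the same label. By (9), Lemma 4 and induction, corresponding descendants of $Q$ and $Q'$ have the same positions and labels. Translate the indices for $y'$ so that $Q'=Q$. By Proposition 1b), on each quiet child $Q_0$ of $Q$ the blocks of level 0 have the same symbols, as well as the same positions.

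Let $q\in Q_0$ be a block of level 0 at distance more than $r$ from the complement of $Q_0$. By Lemma 3, every site within $r$ of $p(q)$ that is occupied in either array comes from $Q_0$. So $y$ and $y'$ agree on $p(q)+[-r,r]^d$.

The block $Q_0$ has side $L_{k-1}/16$. For large $k$, the number of sites $p(q)\in\mathcal C(P)$ obtained in this way is therefore at least
$$\Big(\frac{N_k}{64}\Big)^d\Big(\frac{N_{k-1}}{4}\Big)^d\Big(\frac{L_{k-1}}{32}\Big)^d=\big(2^{-13}L_{k+1}\big)^d. \tag{11}$$
Different blocks $P$ give different sites. Their cells cover $\mathbb Z^d$ and have $(L_{k+1}+1)^d$ sites each, which gives the stated density. ∎

**Proof of Theorem 1.** Let $\mu$ be an invariant measure on $X$. Since $\pi$ is onto, $\mu$ lifts to a measure on $Y$, and averaging over large cubes gives an invariant lift. Let $\nu$ and $\nu'$ be invariant lifts, with conditional measures $\nu_x$ and $\nu'_x$ on the fibers. The measure $\theta=\int\nu_x\times\nu'_x\,d\mu(x)$ is invariant, and it is carried by pairs with $\pi(y)=\pi(y')\in X_0$. The same is true of almost every ergodic component $\theta_0$ of $\theta$.

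By Proposition 2 and the ergodic theorem,
$$\theta_0\big\{(y,y'):y=y'\text{ on }[-r,r]^d\big\}\ge2^{-14d}\qquad\text{for every }r.$$
Letting $r\to\infty$, we see that the diagonal has positive measure under $\theta_0$. It is invariant, so it has measure 1. Hence $\theta$ is carried by the diagonal. This means that, for almost every $x$, the measures $\nu_x$ and $\nu'_x$ are the same point mass. So $\nu=\nu'$, and $\pi$ is one-to-one on a set of full measure. ∎

## III. Proofs of Theorems 2 and 3

Since $d+1\ge3$, the lattice $\Gamma$ is locally rigid. After a conjugation in $G$ we may therefore assume that its matrices have algebraic entries [Rag, Chapters VI and VII]. We give $G$ a right invariant Riemannian metric, which descends to $X_M$.

**Proposition 3.** There is a bi-Lipschitz embedding of $X_M$ in some $\mathbb R^D$ under which the action $T$ is feasible.

Proof. Conditions i) and ii) can be checked in the Riemannian metric. Left translation by $u_v$ has Lipschitz constant at most $\|\operatorname{Ad}u_v\|$, which grows polynomially in $|v|$. This gives i).

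As $\Gamma$ is discrete and $X_M$ is compact, there is a neighborhood $\Omega$ of the identity in which no other element fixes a point of $X_M$. Let $0<|v|\le2^n$, and write $u_vx=hx$ with $\operatorname{dist}(h,1)=\operatorname{dist}(u_vx,x)$. For every $m$, the element
$$A^{-m}h^{-1}u_vA^{m}=(A^{-m}h^{-1}A^m)\,u_{2^{-m}v}$$
fixes $A^{-m}x$. Take $m=n+m_0$, with $m_0$ a large constant. Conjugation by $A^m$ multiplies matrix entries by at most $4^m$. So there is a small constant $c>0$ such that this element lies in $\Omega$ whenever $\operatorname{dist}(h,1)\le c\,4^{-n}$. In that case $h=u_v$, which is impossible for small $c$ because $|v|\ge1$. This gives ii).

For the embedding, choose a compact set $F\subset G$ with $F\Gamma=G$, and a small rational $\kappa>0$. Choose finitely many rational matrices $g_i$ within $\kappa$ of $F$, such that each point of $F$ is within $\kappa/2$ of one of them. Put $\psi_i(g)=\max(0,\kappa-|g-g_i|)$. We take $\kappa$ so small that each $G\cap\operatorname{supp}\psi_i$ injects into $X_M$. We also require that the closed $4\kappa$-neighborhood of $F$ consist of invertible matrices and meet no other component of the orthogonal group. Define
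$$\iota(g)=\Big(\sum_{\gamma\in\Gamma}\psi_i(g\gamma),\ \sum_{\gamma\in\Gamma}\psi_i(g\gamma)\,g\gamma\Big)_i . \tag{12}$$

This is a Lipschitz function on $X_M$. At each point some scalar entry is at least $\kappa/2$, and dividing the corresponding matrix entry by it recovers a representative of the point. So $\iota$ is bi-Lipschitz. On a compact set of invertible matrices only finitely many $\gamma$ contribute to (12). There $\iota$ is Lipschitz and can be evaluated in polynomial time.

We now describe the algorithm on input $(n,v,w)$. Let $m$ be a large constant multiple of $n$, and compute with $2m$ binary places. Look for an index $i$ at which the scalar entry of $w$ is at least $\kappa/4$, and divide to obtain a matrix $g'$. With $J$ the matrix of the quadratic form, test whether
$$|g'-g_i|\le2\kappa,\qquad |g'^{\top}Jg'-J|\le2^{-m},\qquad|\iota(g')-w|\le2^{-m}.$$
Reject if there is no such index or if a test fails. There is no rejection if $w$ is within $2^{-2m}$ of $\iota(X_M)$. The map $g\mapsto g^\top Jg$ is a submersion from the invertible matrices to the symmetric ones. So if the tests are passed, some $g\in G$ has $|g-g'|=O(2^{-m})$ and $|\iota(g)-w|=O(2^{-m})$.

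It remains to compute $\iota(u_vg)$. The identity
$$u_v=A^n\,u_{2^{-n}v}\,A^{-n}$$
expresses $u_v$ as a product of $2n+1$ matrices from a fixed compact set $S\subset G$. Let $F_1$ be the compact set of elements of $G$ with norm at most $1+\max_F|\cdot|$. There is a finite set $\Gamma_0\subset\Gamma$ such that each element of $SF_1$ is moved into $F$ by right multiplication by some element of $\Gamma_0$.

Apply the $2n+1$ factors to $g'$ one at a time. After each, multiply on the right by the element of $\Gamma_0$ that makes the computed norm least. The corresponding exact products stay in $F_1$, and each step enlarges the error bound by a constant factor. Finally apply $\iota$. The total error is $2^{O(n)-m}$, which is at most $2^{-n}$ by the choice of $m$. The running time is polynomial, and this gives iii). ∎

**Proof of Theorem 2.** We use two known facts. The action of $G$ on $X_M$, with Haar measure $\mu$, is mixing [HM], and indeed mixing of all orders [Moz3]. The action of the full horospherical group $\{u_t:t\in\mathbb R^d\}$ on the compact space $X_M$ is uniquely ergodic [V].

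The first fact shows that $T$ is mixing of all orders for $\mu$, and in particular ergodic. Let $\mu'$ be any $T$-invariant measure. Then $\int_{[0,1]^d}(u_t)_*\mu'\,dt$ is invariant under every $u_t$, so it equals $\mu$. Each $(u_t)_*\mu'$ is $T$-invariant, and an ergodic measure is extremal. Hence $(u_t)_*\mu'=\mu$ for almost every $t$, and so $\mu'=\mu$. Thus $T$ is uniquely ergodic, and Proposition 3 and Theorem 1 provide $Y_M$.

Consider the maximal spectral type of the $\mathbb R^d$-action $u_t$ on functions of mean zero. By ergodicity it has no atom at 0. For $s>0$ and $O\in SO(d)$, the element $\operatorname{diag}(s,O,1/s)$ of $G$ conjugates $u_t$ to $u_{sOt}$. So the spectral type is preserved by all rotations and dilations. These act transitively on $\mathbb R^d\setminus\{0\}$, and a homogeneous space has only one invariant measure class. The type is therefore Lebesgue. Restricting to $\mathbb Z^d$ reduces the spectrum modulo $\mathbb Z^d$, which gives Lebesgue spectrum of infinite multiplicity on the torus. Mixing and spectrum pass to $Y_M$ through the conjugacy. ∎

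**Proof of Corollary 1.** Recode $Y_M$ by Wang tiles, and take the tiles as particle types. Give energy 1 to each mismatched adjacent pair and energy 0 to each matched pair. The ground states are exactly the invariant measures on $Y_M$, so there is only one, $\nu$.

Let $f$ assign strengths to the types, and regard it as a function of the symbol at the origin. By unique ergodicity, for every $y\in Y_M$ the autocorrelation coefficients of the array $(f(y_v))_v$ exist and equal the correlation coefficients of $f$ under $\nu$. The diffraction is thus the periodic extension of the spectral measure of $f$. By Theorem 2, that measure is an atom of mass $|\int f\,d\nu|^2$ at 0 plus an absolutely continuous measure. ∎

**Proof of Theorem 3.** A measurable conjugacy of $Y_M$ with $Y_{M'}$ gives one between the actions of the ergodic unipotent element $u_{e_1}$ on $G/\Gamma$ and on $G/\Gamma'$. The group $G$ is connected and simple, with trivial center. By the rigidity theorem for unipotent translations [W], [Rat], such a conjugacy agrees almost everywhere with a map $g\Gamma\mapsto\beta(g)g_0\Gamma'$, where $\beta$ is an automorphism of $G$ and $\beta(\Gamma)=g_0\Gamma'g_0^{-1}$. So $M$ and $M'$ have isomorphic fundamental groups. They are closed hyperbolic manifolds of dimension at least 3, so they are isometric by Mostow's theorem [Mos]. ∎

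## IV. Conclusions

Local rules that determine the frequency of every pattern need not produce any long range correlation. They can force mixing of all orders and Lebesgue spectrum, with finitely many square tiles in one orientation. More generally, every feasible action is of finite type up to measurable conjugacy, whether or not it has a substitution structure.

The tilings we construct are still hierarchical. However, the hierarchy is almost everywhere a function of the system being simulated, so no measurable invariant detects it. This is why mixing, spectrum and rigidity can all be imported unchanged from homogeneous dynamics.

The results have limits. The tile sets are very large, we obtain no useful rate of decay for correlations between individual tiles, and Corollary 1 concerns zero temperature only. As with all Wang tilings, the underlying lattice remains, so the mixing is for $\mathbb Z^d$ and not for $\mathbb R^d$. Finally, $Y_M$ may contain exceptional tilings with patterns of frequency zero. We do not know whether these can be excluded.

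**Open Problem.** Is $X_M$ measurably conjugate to a subshift of finite type that is minimal as well as uniquely ergodic?
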